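\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\DD}{\mathbb D}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bP}{\mathbf P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\kk}{\Bbbk}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\step}[1]{\par\vspace{0.5em}\noindent\textbf{#1}\par\nopagebreak}

\title{$R$-equivalence on Cubic Surfaces over $2$-adic Fields:\\ Arbitrary Reduction}
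\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a smooth cubic surface over a finite extension $k$ of $\Q_2$. Kanevsky, Salazar and Harvey showed that $V(k)/R$ has exponent at most $2$ when $V$ has good reduction and all rational points of the reduction are Eckardt points. We determine $R$-equivalence with no hypothesis on the reduction: it coincides with Brauer equivalence. In particular, $V(k)/R$ injects into $CH_0(V)$ and is an abelian group of order $1$, $2$, $3$, $4$ or $9$. We also prove that over every field of characteristic zero the kernel of the map from $V(k)/R$ to the Chow group has exponent at most $2$.
\end{abstract}

\section{Introduction}

Let $V$ be a smooth cubic surface over a field $k$ of characteristic zero, with $V(k)\neq\emptyset$. Two $k$-points are \emph{$R$-equivalent} if a chain of rational curves over $k$ joins them. They are \emph{Brauer equivalent} if every element of $\Br V$ takes the same value at both. We have
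\[
R\text{-equivalent}\ \Longrightarrow\ \text{rationally equivalent}\ \Longrightarrow\ \text{Brauer equivalent}.
\]
Over a $p$-adic field the second implication can be reversed \cite{CT83}. The first could be reversed if universal torsors with a point were rational, as Colliot-Th\'el\`ene and Sansuc asked \cite[\S2.8]{CTS87}. Their question has a positive answer for del Pezzo surfaces of degree $4$ \cite{TZ} and a negative answer in degree $2$ \cite{STZ}. Cubic surfaces lie between these two results.

The chord construction makes $V(k)/R$ a commutative Moufang loop, the product of a part of exponent $2$ and a part of exponent $3$ \cite{Manin}. The main theorem of Kanevsky, Salazar and Harvey \cite{KSH} says that the second part vanishes if $k$ is $2$-adic, $V$ has good reduction, and all rational points of the reduction are Eckardt points. For good reduction more already follows from the literature. Koll\'ar's specialization theorem \cite[Thm.~2]{Kol04} and Swinnerton-Dyer's theorem over finite fields \cite{SD81} together show that $V(k)/R$ is then a point. What remains is bad reduction, where $R$-equivalence can be non-trivial and the action on the $27$ lines can be wildly ramified.

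\subsection{Main Results}

\begin{thmA}
Let $V$ be any smooth cubic surface over a finite extension $k$ of $\Q_2$. Two points of $V(k)$ are $R$-equivalent if and only if they are Brauer equivalent. In particular, $V(k)/R\to CH_0(V)$ is injective.
\end{thmA}

\begin{corollary}
In this situation, if $V(k)\ne\emptyset$, the loop $V(k)/R$ is one of the groups $0$, $\Z/2$, $(\Z/2)^2$, $\Z/3$, $(\Z/3)^2$. It is trivial whenever $\Br V=\Br k$.
\end{corollary}
\begin{proof}
By Theorem A it embeds in $\operatorname{Hom}(\Br V/\Br k,\Q/\Z)$, and $\Br V/\Br k$ is one of these five groups \cite{SD93}.
\end{proof}

For the part of exponent $3$ we need no hypothesis on the field. This gives the conclusion of \cite{KSH} in a general form.

\begin{thmB}
Let $V$ be a smooth cubic surface over any field $k$ of characteristic zero. Rationally equivalent points of $V(k)$ have the same component in the part of exponent $3$ of $V(k)/R$. Hence $V(k)/R$ is trivial or of exponent $2$ whenever $CH_0(V)$ has no $3$-torsion.
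\end{thmB}

Theorem B is proved in Section~\ref{sec:B}. It combines a degree reduction in the manner of Coray and Colliot-Th\'el\`ene \cite{Coray,CT20} with the net of quadrics that Alexeev and Schreieder \cite{AS} attach to a point of degree four. What we add is to follow $R$-equivalence classes through both constructions.

Section~\ref{sec:A} treats the part of exponent $2$. The surface acquires a line over an extension of odd degree, where \cite{TZ} applies, and the problem is to come back down. Our tool is a rigidity theorem for families of classes on the Berkovich line (Theorem~\ref{thm:rigid}). It rests on patching, in the style of Harbater--Hartmann--Krashen and Mehmeti \cite{HHK,Meh}. We apply it to a minimal equation of $V$, a variant with real weights of Koll\'ar's semistable equations \cite{Kol97}.

Section~\ref{sec:A} uses that the residue field is finite of characteristic $2$. We make no claim about the part of exponent $2$ over other fields, and we do not prove that the universal torsors are rational.

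\subsection{Timeline of Prior Work}

\begin{itemize}
\item \textbf{1972:} Manin \cite{Manin} develops the loop structure on $V(k)/R$, its norm for quadratic extensions, and Brauer equivalence.
\item \textbf{1981:} Swinnerton-Dyer \cite{SD81} proves triviality over finite fields, and over $p$-adic fields for good reduction outside three exceptional types.
\item \textbf{1983:} Colliot-Th\'el\`ene \cite{CT83} shows that universal torsors detect rational equivalence of zero-cycles on geometrically rational surfaces with a point.
\item \textbf{2004:} Koll\'ar \cite{Kol04} proves that specialization of $R$-equivalence is bijective for smooth, separably rationally connected reduction.
\item \textbf{2026:} Kanevsky, Salazar and Harvey \cite{KSH} study the all-Eckardt case. Tschinkel and Zhang \cite{TZ} prove rationality of universal torsors in degree $4$, which covers cubic surfaces containing a line. Alexeev and Schreieder \cite{AS} prove the Cassels--Swinnerton-Dyer conjecture for cubic surfaces. Scavia, Tschinkel and Zhang \cite{STZ} find conic bundles on which $R$-equivalence is strictly finer than rational equivalence.
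\end{itemize}

\section{Background}

All base fields have characteristic zero. The surface $V$ has equation $F=0$ and a $k$-point, so it is unirational \cite{Kol02}. The letter $k'$ denotes an arbitrary extension of $k$.

\subsection{The Loop of $R$-equivalence Classes}

\begin{fact}\label{fact:R}
\begin{enumerate}
\item[(i)] A rational map $Y\dashrightarrow Y'$ of smooth projective varieties induces a map $Y(k)/R\to Y'(k)/R$, which agrees with evaluation where that is defined. It depends only on the class of the rational map in $Y'(k(Y))/R$, and it is bijective if the generic fibre is rational.
\item[(ii)] On a projective scheme over a discrete valuation ring, $R$-equivalent points have $R$-equivalent specializations.
\item[(iii)] Over a henselian non-trivially valued field, two $R$-equivalent points of $V$ are the images of $0$ and $\infty$ under a single morphism $\PP^1\to V$.
\end{enumerate}
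\end{fact}
\noindent Part (i) follows from (ii) and birational invariance \cite[Prop.~10]{CTS77}. For (ii) and (iii) see \cite{Kol04}.

We recall the results of \cite[\S\S11--15]{Manin}. Put $M(k')=V(k')/R$. Every class is Zariski dense, and taking the third point on a line defines an operation $\circ$ on $M(k')$. Fix a point $o\in V(k)$ whose class satisfies $o\circ o=o$, for instance a smooth point of a general tangent plane section. With $x+y=o\circ(x\circ y)$ we have $x\circ y=-(x+y)$ and
\[
M(k')=M_2(k')\times M_3(k'),
\]
where $M_2$ is an abelian group of exponent dividing $2$ and $M_3$ is a loop of exponent dividing $3$. We write $[x]=3x$ for the component of $x$ in $M_2$. Thus $[x]+[y]+[z]=0$ for collinear points, and $[x]=0$ if and only if $x$ is $R$-equivalent to $x\circ x$.

If $P$ is a point over a quadratic \'etale algebra, the class of $P\circ\bar P$ depends only on the class of $P$. We call it the \emph{quadratic norm}. If $E$ is a smooth plane section over $k'$ with a $k'$-point, then $x\mapsto[x]$ extends uniquely to a homomorphism
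\begin{equation}\label{eq:pic}
\Pic E\to M_2(k'),\qquad D\mapsto [D].
\end{equation}
It kills the hyperplane class $h$ and commutes with extension of $k'$.

\begin{lemma}\label{lem:spray}
Given finitely many points $x$ of $V$ over extensions of $k$, there is a rational map $\Psi:V\times\mathbb A^2\dashrightarrow V$ over $k$, defined at each $(x,0)$, such that $\Psi(\cdot,0)$ is the identity and each $\Psi(x,\cdot)$ is \'etale at $0$. In particular, classes are open over complete valued fields.
\end{lemma}
\begin{proof}
Choose $p:\mathbb A^2\dashrightarrow V$ \'etale at $0$ with $p(0)$ general, and put $\Psi(x,u)=(x\circ p(0))\circ p(u)$.
\end{proof}

\subsection{Results on Torsors}

Let $H$ be the hyperplane class and let $\Lambda=H^\perp\subset\Pic\bar V$ be the root lattice $E_6$. Let $T$ be the torus with character group $\Lambda$. Its cocharacter group is $\Lambda^*=\Pic\bar V/\Z H$. There is a $T$-torsor over $V$ of type $\Lambda\hookrightarrow\Pic\bar V$ which is trivial at $o$ \cite{CTS87}. Evaluating it respects rational equivalence and gives a homomorphism
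\[
\theta:M(k')\to H^1(k',T).
\]
The N\'eron--Severi torus is an extension of $T$ by $\Gm$. By Hilbert's Theorem 90, $\theta$ therefore separates the same points as the universal torsor does.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item[(i)] If $V$ contains a line over $k'$, then $\theta$ is injective on $M(k')$.
\item[(ii)] If $k$ is $p$-adic, Brauer equivalent points of $V(k)$ are rationally equivalent.
\end{enumerate}
\end{theorem}
\noindent For (i), contract the line and use \cite[Thm.~1.1]{TZ}: in characteristic zero, a universal torsor with a rational point over a quartic del Pezzo surface is rational. Part (ii) is \cite[Prop.~4]{CT83} combined with local duality for tori.

\subsection{The Galois Action on the Lines}

Let $G\subset W(E_6)$ be the image of the Galois group of $k$. A pair of roots $\pm\alpha$ corresponds to a double-six $(a_i,b_i)_{1\le i\le6}$ with $b_i-a_i=\alpha$, and its stabilizer is $S_6\times\Z/2$. If $G$ preserves $\pm\alpha$, we call the double-six \emph{stable}. The actions on $\{\pm\alpha\}$ and on the six indices then define \'etale algebras $K$ and $B$ of degrees $2$ and $6$.

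The surface is rational over $K$, where it has a point and a stable set of six skew lines. It is also rational over each factor of $B$, where it has a stable pair of skew lines. If $B$ has a quadratic factor, then $V$ contains a line. We write $\Nm_K$ and $\Nm_B$ for the groups of norms from $K\otimes k'$ and $B\otimes k'$ in $k'^*$, and $U$ for the norm-one torus of $K$.

\begin{lemma}\label{lem:galois}
Suppose that $V$ contains no line over $k$ and is not $k$-rational.
\begin{enumerate}
\item[(i)] If $(\Lambda/2\Lambda)^G\neq0$, there is a stable double-six. Each non-zero $2$-primary element of $H^1(G,\Lambda^*)$ comes from $H^1(G,\Z\alpha)$ for a stable double-six $\pm\alpha$.
\item[(ii)] A stable double-six gives an exact sequence $1\to U\to T\to T'\to1$ with $T'=R_{B/k}\Gm/\Gm$. The kernel of $H^1(k',U)=k'^*/\Nm_K\to H^1(k',T)$ is the image of $\Nm_B$.
\item[(iii)] If $k$ is $2$-adic, then $V$ acquires a line over a tower of cubic extensions of $k$.
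\end{enumerate}
\end{lemma}
\begin{proof}
(i) This is essentially in \cite{SD93}. The $63$ non-zero elements of $\Lambda/2\Lambda$ correspond to the $27$ lines and the $36$ pairs of roots. The $2$-primary part of $H^1(G,\Lambda^*)$ equals that of $H^1(G,\Lambda)$ and of $H^1(G,\Pic\bar V)$, and it is killed by $2$ \cite{SD93}. So it is the image of $(\Lambda/2\Lambda)^G$ under the coboundary, which sends $\alpha$ to the cocycle $g\mapsto(g\alpha-\alpha)/2\in\Z\alpha$.

(ii) The group $\Lambda^*/\Z\alpha$ is generated by the $a_i$ with the one relation $\sum a_i=0$, which gives the sequence. The twelve lines define a map to it from
\[
1\to R_{B/k}U\to R_{K\otimes B/k}\Gm\to R_{B/k}\Gm\to1.
\]
On the left this map is the norm, up to sign, and on the right it is surjective on $k'$-points. So the coboundary $T'(k')\to H^1(k',U)$ has the stated image.

(iii) The group $G$ is solvable. If $5$ divides $|G|$, the list of maximal subgroups of $W(E_6)$ and of its simple subgroup \cite{ATLAS} shows that $G$ preserves a line or a double-six. A solvable subgroup of $S_6$ containing a $5$-cycle fixes an index, so in the second case $V$ is rational. Hence $5\nmid|G|$. A Sylow $2$-subgroup fixes one of the $27$ lines. Its fixed field has degree a power of $3$, so it is tame, and it is a tower of cubic extensions.
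\end{proof}

\section{Proof of Theorem B}\label{sec:B}

Write $V^{(n)}$ for the $n$-th symmetric power. We begin with three lemmas. The first allows us to apply Fact~\ref{fact:R}(i) to $V^{(n)}$ as if it were smooth.

\begin{lemma}
The map $\operatorname{Hilb}^n(V)(k)/R\to V^{(n)}(k)/R$ is bijective.
\end{lemma}
\begin{proof}
Suppose that each fibre of a proper morphism, over every field, has exactly one class. Then points and rational curves lift, so the morphism is bijective on classes. The fibres here are products of Weil restrictions of punctual Hilbert schemes $H_e$, so it suffices to show that $H_e$ has one class over every field. Consider the pairs of ideals $J\subset J'$ of colengths $e$ and $e-1$. They map to $H_{e-1}$ with projective spaces as fibres, and they map onto the rational points of $H_e$. Induction on $e$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:cancel}
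For $n\geq4$, adding $o$ is a bijection $V^{(n)}(k)/R\to V^{(n+1)}(k)/R$.
\end{lemma}
\begin{proof}
We first find a linear system of dimension at least $n+2$ whose general member is geometrically integral of geometric genus at most $n$. The system $|dH|$ has genus $g_d=3d(d-1)/2+1$ and dimension $g_{d+1}-1$, so it works for $g_d\le n\le g_{d+1}-3$. As $g_2=4$, there remain $n=g_d-2$ and $n=g_d-1$ with $d\geq3$. For these, impose double points at two general $k$-points. The genus drops by at least $2$, and the dimension is at least $g_d+3d-7\geq n+2$. This system contains $\Pi+\Pi'+|(d-2)H|$ for all plane sections $\Pi,\Pi'$ through the two points, so its general member is integral by Bertini's theorem.

Let $Y$ be a smooth projective model of the variety of quadruples $(C,Z,Z',w)$. Here $C$ is the normalization of a general member, $w\in C$, and $Z,Z'$ are effective divisors of degrees $n+1,n$, with $Z'$ non-special and $Z\sim Z'+w$. The maps
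\[
(Z,w):Y\dashrightarrow V^{(n+1)}\times V,\qquad (Z',w):Y\dashrightarrow V^{(n)}\times V
\]
have rational generic fibres: one chooses $C$ in a linear system, and then a divisor in $|Z-w|$ or in $|Z'+w|$. So both are bijective on classes. The maps $Z$ and $Z'+w$ from $Y$ to $V^{(n+1)}$ are joined by a pencil, so they agree on classes. Hence $(Z',w)\mapsto(Z'+w,w)$ is bijective on classes. Take $w=o$.
\end{proof}

\begin{lemma}\label{lem:four}
There is a map $V^{(4)}(k)/R\to M(k)$ that sends the cycle $(x)+3(o)$ to $-2x$ for every $x\in V(k)$.
\end{lemma}
\begin{proof}
\step{Step 1: The construction of \cite[\S4]{AS}}
Take four general points $p_0,\dots,p_3$ of $V$ as coordinate vertices, and put $a_{ij}=\partial_jF(p_i)$. Consider the bivectors $u=\sum_{i<j}u_{ij}\,p_i\wedge p_j$, with $u_{ji}=-u_{ij}$, that satisfy
\begin{equation}\label{eq:u}
\textstyle\sum_j a_{ij}u_{ij}=0\qquad(0\le i\le3).
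\end{equation}
They form a vector space that depends only on the unordered quadruple. The vectors $\sum_ju_{ij}p_j$ are tangent to $V$ at $p_i$. When non-zero, they define a subscheme $Z\subset V$ of length $8$. The quadric $\sum q_{ij}x_ix_j$ contains $Z$ if $\sum_jq_{ij}u_{ij}=0$ for each $i$. These four equations sum to zero, so they have three independent solutions $Q_1,Q_2,Q_3$.

If the $Q_i$ meet in a finite scheme, that scheme is $Z$, and $F=\sum H_iQ_i$ for unique linear forms $H_i$. If moreover the $H_i$ are independent, their common zero is a point $p\in V$. Both conditions are open.

\step{Step 2: A special solution}
Impose $u_{01}=0$. For $i=0,1$ put $\lambda_i=a_{2i}u_{i2}$ and $\rho_i=a_{i2}a_{23}a_{3i}/(a_{i3}a_{32}a_{2i})$. Then \eqref{eq:u} reads
\[
a_{i3}u_{i3}=-a_{i2}u_{i2}\quad(i=0,1),\qquad a_{23}u_{23}=\lambda_0+\lambda_1=\rho_0\lambda_0+\rho_1\lambda_1 .
\]
As a function of $p_i$, $\rho_i$ is not constant, since it vanishes on the tangent section at $p_3$. So $\rho_0,\rho_1,1$ are distinct in general. The solution is then unique up to a scalar, and its other five entries are non-zero. In particular, the solutions of \eqref{eq:u} form a pencil. For the special solution we may take
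\[
Q_1=x_0x_1,\qquad Q_{2+i}=\frac{x_ix_2}{u_{i2}}+\frac{x_2x_3}{u_{23}}+\frac{x_3x_i}{u_{3i}}\quad(i=0,1),
\]
and these meet in a finite scheme.

In the plane $x_1=0$, the conics $Q_2,Q_3$ meet in the divisor $D=2p_0+p_2+p_3$ of the smooth cubic $H_2Q_2+H_3Q_3=0$. Let $r$ be the point $H_2=H_3=0$ of this cubic. Comparing divisors in $Q_2/Q_3=-H_3/H_2$ gives $r\sim D-h$, that is,
\[
r=(p_0\circ p_2)\circ(p_0\circ p_3).
\]
In the plane $x_0=0$ we find likewise $r'=(p_1\circ p_2)\circ(p_1\circ p_3)$. The pair $(r,r')$ is general, so the line $H_2=H_3=0$ joining them is not in $V$. On this line $F=H_1x_0x_1$. Hence the $H_i$ are independent and $p=r\circ r'$.

\step{Step 3: Passing to classes}
We have a rational map to $V$ from a $\PP^1$-bundle over an open set of $V^{(4)}$, and it is defined at the special solutions. It induces a map $V^{(4)}(k)/R\to M(k)$. Choose a general quadruple with $p_0$ in the class of $x$ and $p_1,p_2,p_3$ in the class of $o$. Then $r=2x$ and $r'=0$ in $M(k)$, so $p=-2x$.
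\end{proof}

\begin{proof}[Proof of Theorem B]
Let $x,y$ be rationally equivalent. Then $(x)+Z$ and $(y)+Z$ are $R$-equivalent in a symmetric power for some effective cycle $Z$. On a smooth curve through $o$ and the support of $Z$ there is an effective $Z'$ with $Z+Z'\sim m(o)$ and $m\ge3$. So $(x)+m(o)$ and $(y)+m(o)$ are $R$-equivalent. By Lemma~\ref{lem:cancel} the same holds with $m=3$. Lemma~\ref{lem:four} gives $-2x=-2y$, and these are the components of $x$ and $y$ in $M_3(k)$.
\end{proof}

\section{Proof of Theorem A}\label{sec:A}

From now on $k$ is a finite extension of $\Q_2$, with uniformizer $\pi$ and residue field $\kappa$. We will show that $M_2$ injects under cubic extensions of $k$.

\subsection{Patching}

A \emph{valued field} will mean a complete extension $\Omega$ of $k$ with countable value group in $\mathbb R_{>0}$. Let $\bP$ be the Berkovich projective line over $\Omega$, and let $\cH(v)$ be the completed residue field at a point $v$. Let $\eta_\rho$ be the point $|\sum a_mt^m|=\max|a_m|\rho^m$, and let $I$ be the segment formed by $0$, $\infty$ and the $\eta_\rho$. We call $\cH(\eta_\rho)$ a \emph{Gauss extension} of $\Omega$. An analytic map to $V$ from a connected domain in a smooth curve is the same as a point of $V$ over its field of meromorphic functions.

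\begin{lemma}\label{lem:open}
Let $v$ be a point of an open or affinoid domain in a smooth analytic curve. Every class in $M(\cH(v))$ is the value of an analytic map to $V$ defined near $v$. If two such maps have $R$-equivalent values at $v$, they are joined by a rational curve over the meromorphic functions near $v$. In particular, their values are $R$-equivalent near $v$.
\end{lemma}
\begin{proof}
By \cite[\S2]{Ber}, the local ring $\cO_v$ is either a henselian valued field dense in $\cH(v)$, or a henselian discrete valuation ring containing its residue field $\cH(v)$. In the first case, the $\cO_v$-points of any $\cO_v$-variety are dense in its $\cH(v)$-points. Apply this to $V$ and to the variety of rational curves of a given degree through two points. In the second case, Lemma~\ref{lem:spray} writes any $g\in V(\cO_v)$ as $\Psi(g(v),u)$ with $u\in\cO_v^2$. So $g$ is $R$-equivalent to the constant $g(v)$ over the fraction field. Now use Fact~\ref{fact:R}.
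\end{proof}

A \emph{section} over an open set $W\subset\bP$ is a family of classes $\gamma(v)\in M_2(\cH(v))$, $v\in W$, that is locally represented by an analytic map to $V$. Sections form a sheaf, whose stalks are the groups $M_2(\cH(v))$ by Lemma~\ref{lem:open}. They can be pulled back and evaluated at points over valued extensions. Chord constructions can be made over fields of meromorphic functions, and they specialize. Hence $[g]$ is a section for every analytic map $g$, and sums and quadratic norms of sections are sections. A section is \emph{constant} if it comes from $M_2(\Omega)$.

\begin{proposition}\label{prop:patch}
Every section over $\bP$ is constant.
\end{proposition}
\begin{proof}
\step{Step 1: Gluing nearby maps}
A point $w$ of type $3$ divides $\bP$ into two affinoids $D^\pm$ that meet only at $w$. Let $x_n\to x$ in $V(\cH(w))$, and choose $\Psi$ for $x$ as in Lemma~\ref{lem:spray}. We claim that for large $n$ there are $u_n^\pm\in\cO(D^\pm)^2$, tending to $0$, with
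\[
\Psi(x,u_n^-)=\Psi(x_n,u_n^+).
\]
The linearization of this equation at $x_n=x$, $u^\pm=0$ is an invertible matrix applied to $u^--u^+$. The map $\cO(D^-)\oplus\cO(D^+)\to\cH(w)$ is surjective because $H^1(\bP,\cO)=0$, and so it is open. Successive approximation proves the claim.

\step{Step 2: Removing a cut point}
Let $\gamma$ be a section. By compactness there is a finite set $\Sigma$ of points of type $3$ such that $\gamma$ is represented by an analytic map near the closure of each component of $\bP\setminus\Sigma$. (These closures form a nice cover in the sense of \cite{Meh}.) We show how to remove one point $v$ from $\Sigma$.

Write $v$ as the boundary point of a disc $|p|\le r$, with $p\in\Omega[t]$ irreducible. Let $g_1$ and $g_2$ be the maps on the inner and outer components next to $v$. By Lemma~\ref{lem:open} there is a rational curve $f$, with $f(0)=g_1$ and $f(\infty)=g_2$, over the meromorphic functions on a neighbourhood $A=\{r_1\le|p|\le r_2\}$ of $v$. We take $A$ small, with boundary points $v_1,v_2$ of type $3$. Choose $\xi=ap^m$ with $|\xi(v_1)|<1<|\xi(v_2)|$. The maps $f(\xi^n)$ represent $\gamma$ on $A$, and their values at $v_i$ converge to $g_i(v_i)$.

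Choose $\Psi$ for both points $g_i(v_i)$. By Step 1, for large $n$ we can modify $g_1$ and $f(\xi^n)$ so that they agree at $v_1$, and hence glue. The modifications tend to $0$, so the values at $v_2$ still converge to $g_2(v_2)$, and we can glue at $v_2$ in the same way. Modification by $\Psi$ changes no classes. This removes $v$.

When $\Sigma$ is empty, $\gamma$ is represented by a morphism $\PP^1_\Omega\to V$, so it is constant.
\end{proof}

\begin{corollary}\label{cor:gauss}
The map $M_2(\Omega)\to M_2(\Omega')$ is injective in the following cases.
\begin{enumerate}
\item[(i)] $\Omega'$ is a Gauss extension.
\item[(ii)] $\Omega'$ is the completed function field of a smooth curve over $\cO_\Omega$ at a component of the special fibre that has a rational point.
\end{enumerate}
\end{corollary}
\begin{proof}
(i) A constant $x$ that vanishes at $\eta_\rho$ vanishes near some point $w\in I$ of type $3$. The family equal to $x$ on one side of $w$ and to $0$ on the other is then a section over $\bP$. So $x=0$.

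(ii) The tube of the rational point is an open unit disc. As $\rho\to1$, its points $\eta_\rho$ tend to the point that defines $\Omega'$. Apply Lemma~\ref{lem:open} and (i).
\end{proof}

\subsection{Rigidity}

Fix a cubic extension $L/k$. Call a section \emph{negligible} if each of its values $\gamma(v)$ vanishes in every valued extension of $\cH(v)$ that contains a copy of $L$.

\begin{theorem}\label{thm:rigid}
A negligible section over a neighbourhood of $I$ is constant near $I$.
\end{theorem}
\begin{proof}
By Corollary~\ref{cor:gauss}, applied to the fields $\cH(v)$ with $v\in I$, we may make finitely many Gauss extensions of $\Omega$. So we assume that its value group is dense.

The set of $v$ for which $\cH(v)$ contains $L$ is open, and negligible sections extend by zero over it. Proposition~\ref{prop:patch} therefore gives the following rule.
\begin{quote}
$(*)$ Let $\gamma$ be negligible over $W$ and let $\phi\in\Omega(t)$. If $\cH(v)$ contains $L$ whenever $\phi(v)\notin W$, then $\phi^*\gamma$ is constant.
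\end{quote}

\step{Step 1: One hole}
Let $N$ be a power of $2$, let $\tau\in\Omega^*$, and put $\Delta=\{|t^N/\tau-1|<1\}$. We claim that a negligible section over an open set containing $\bP\setminus\Delta$ satisfies $\gamma(0)=\gamma(\infty)$.

Suppose first that $L=k(c^{1/3})$, and take $\phi=(\tau/c)^Nt^3$. Modulo cubes, $\phi^N/\tau$ equals $1/c$. If $\phi(v)\in\Delta$, then $\phi^N/\tau$ is a principal unit of $\cH(v)$, and hence a cube. So $(*)$ applies.

Otherwise $L$ is unramified and $|\kappa|\equiv2\pmod3$. Replacing $(N,\tau)$ by $(2N,\tau^2)$ does not change $\Delta$, so we may assume that $N$ is an odd power of $|\kappa|$. Take $\phi=t(1+t^N/\tau)$. If $\phi(v)\in\Delta$, then $t^N/\tau$ is a unit whose residue $s$ satisfies $s^N=1+1/s$. The map $s\mapsto1+1/s$ has order $3$. Its fixed points are the primitive cube roots of unity, and for these $s^N\neq s$. So $s$ has degree $3$ over $\mathbb F_N$, and its degree over $\kappa$ is divisible by $3$. Again $(*)$ applies.

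The case $N=1$ and a M\"obius transformation show that a negligible section defined on a closed disc takes the same value at all rational points of the disc.

\step{Step 2: Annuli}
We claim that a negligible section over an annulus $W=\{r<|t|<1\}$ is constant. Let $a,b$ be points of $W$ over a valued extension, with $|a|\geq|b|$. For $|e|\le|a|$, both roots of $t^2-et+ab$ lie in $W$. The quadratic norm of $\gamma$ along these roots is a negligible section in the variable $e$, defined on this closed disc. If $ab=c^2$, compare its values at $e=a+b$ and $e=2c$. Step 1 gives $\gamma(a)+\gamma(b)=2\gamma(c)=0$.

So $\gamma$ extends to a negligible section on $\bP\setminus\{0,\infty\}$ that is invariant under multiplication by squares. Now let $c=b/a$ be arbitrary, and apply $(*)$ to
\[
\phi=a\,\Nm_{L/k}\bigl((ct+\xi)/(t+\xi)\bigr),
\]
where $\xi$ generates $L$. We get $\gamma(a)=\gamma(ac^3)=\gamma(b)$.

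\step{Step 3: Filling the holes}
Let $\gamma$ be negligible over $W\supset I$. The complement of $W$ is compact, so it meets only finitely many components of $\bP\setminus I$. We modify $\gamma$ inside each of them to obtain a section over $\bP$. Proposition~\ref{prop:patch} then finishes the proof.

After Gauss extensions and a rescaling of $t$, such a component has the form $\{|p|<1\}$. Here $p=p_1(t^N)$, where $N$ is a power of $2$ and $p_1\in\cO_\Omega[t]$ is monic with separable reduction. Choose $r$ with $|2|<r<1$ and $W\supset\{r<|p|<1\}$. Choose $s\in\Omega$ with $r<|s|^N<1$. For $|p(t)|<1$ and $|\mu|<1$ we have $|p_1'(t^N)|=1$ and
\begin{equation}\label{eq:taylor}
\bigl|p(t+\mu)-p(t)-p_1'(t^N)\mu^N\bigr|\le\max(|2|,|\mu|^{2N}).
\end{equation}
Hence $\gamma(t+s)$ is a section over $\{|p|<|s|^N\}$. It suffices to show that it equals $\gamma(t)$ where $r<|p|<|s|^N$.

Fix such a point $t$ and work over its residue field. Put $\tau=-p(t)/p_1'(t^N)$, and define $\Delta$ in the $\mu$-line as in Step 1. By \eqref{eq:taylor}, the section $\mu\mapsto\gamma(t+\mu)$ is defined on $\{|\mu|<1\}\setminus\Delta$. By Step 2, it equals the constant $\gamma(t+s)$ on $\{|\tau|<|\mu|^N<1\}$. Extend it by this constant to $|\mu|\geq1$. Step 1 now gives $\gamma(t)=\gamma(t+s)$.
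\end{proof}

For the rest of this subsection and the next, we assume that \emph{$V$ contains no line over $k$ and is not $k$-rational}.

\begin{corollary}\label{cor:path}
Let $g$ be an analytic map to $V$ from an affinoid domain over $k$ that contains $I$. If $\theta(g(v))=\theta(g(0))$ for all $v\in I$, then $[g(0)]=[g(\infty)]$.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:open} and the compactness of $I$, the family $[g(v)]+[g(0)]$, $v\in I$, extends to a section near $I$. Take the tower of Lemma~\ref{lem:galois}(iii). Over its top field the section vanishes on $I$ by Theorem~\ref{thm:known}(i), and hence near $I$. One step lower it is therefore negligible near $I$. By Theorem~\ref{thm:rigid} it is constant near $I$, and its value at $0$ is zero. Repeat this down the tower.
\end{proof}

\subsection{Two Lemmas on Plane Sections}

Let $E$ be a smooth plane section with origin $y$. The classes in $\Lambda$ have degree $0$ on $E$. So the $T$-torsor, twisted to be trivial at $y$, restricts to a semi-abelian variety
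\[
1\to T\to\cG\to E\to0
\]
with coboundary $\partial(e)=\theta(e)-\theta(y)$. Let $\gamma:E(k')\to M_2(k')$ be the homomorphism $e\mapsto[e]+[y]$. Then $\theta\gamma=3\partial$ is the $2$-primary part of $\partial$.

\begin{lemma}\label{lem:tate}
Let $E$ be a smooth plane section over a Gauss extension $\Omega$ of $k$, and suppose that $E$ is a split Tate curve. If $y,y'\in E(\Omega)$ and $\theta[y]=\theta[y']$, then $[y]=[y']$.
\end{lemma}
\begin{proof}
Pull back along the uniformization $\Gm\to E$. Then $\gamma$ is a section over $\bP\setminus\{0,\infty\}$, and $\cG$ becomes a torus, an extension of $\Gm$ by $T$. So $\theta\gamma(u)=\lambda\cup u$ for a $2$-primary class $\lambda\in H^1(G,\Lambda^*)$.

Suppose that $k_1/k$ is finite and that $\gamma$ vanishes over all valued fields containing $k_1$. Then $\gamma$ kills the norm of every $u\in(k_1\Omega)^*$. To see this, choose $\xi$ such that $\xi$ and $\xi/u$ each generate $k_1\Omega$ over $\Omega$. The pullback of $\gamma$ by $\Nm_{k_1/k}((ut+\xi)/(t+\xi))$ extends by zero to $\bP$, so it is constant.

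If $\lambda=0$, take for $k_1$ a field of odd degree over which $V$ has a line. This shows that $\gamma=0$. Otherwise $\lambda$ comes from a stable double-six, and $u\mapsto\lambda\cup u$ is the map of Lemma~\ref{lem:galois}(ii). Its kernel is $\Nm_K\Nm_B$. Since $V$ is rational over $K$ and over the factors of $B$, this group is killed by $\gamma$.
\end{proof}

The second lemma concerns the closed unit disc $\DD$ and needs some preparation. Let $\breve k$ be the completed maximal unramified extension, with Frobenius $\Fr$. For a semi-abelian variety $\cG_1$, let $\cG_1^u\subset\cG_1(\breve k)$ be the group of points that reduce into the connected unipotent part of the special fibre of the N\'eron model. Put $\cG_1^u(k)=\cG_1^u\cap\cG_1(k)$.

The group $\cG_1^u(k)$ is the set of values $d(1)$ of analytic maps $d:\DD\to\cG_1$ with $d(0)=0$. Indeed, such a map extends to the formal N\'eron model \cite{BS}, and an affine line through the origin of the special fibre lies in its unipotent part. Conversely, that part is an affine space, and a line in it lifts by smoothness, with prescribed values at $0$ and $1$.

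For a torus $T_1$, the component group $\Phi(T_1)$ is the group of inertia coinvariants of the cocharacters \cite{HR}. Let $\Phi\{2\}$ denote the $2$-primary torsion of $\Phi$.

\begin{lemma}\label{lem:neron}
Let $1\to T_1\to\cG_1\to\cG_2\to0$ be an exact sequence of semi-abelian varieties, with $T_1$ a torus, and put $\Phi=\Phi(T_1)$. Suppose that $\Fr-1$ is bijective on $\Phi\{2\}$, or that $\Phi\{2\}\cap(\Fr-1)\Phi=0$. If $b\in\cG_2^u(k)$ lifts to $\cG_1(k)$, then it lifts to $\cG_1^u(k)$.
\end{lemma}
\begin{proof}
The image of $\cG_1^u$ in $\cG_2^u$ is open. Through the Greenberg transform, the cokernel is therefore a connected unipotent group over $\bar\kappa$, and it has finite exponent. Since $H^1(\breve k,T_1)=0$, it is also a subquotient of $\cG_1(\breve k)/\cG_1^u$. The latter is an extension of a finitely generated group by the $\bar\kappa$-points of a semi-abelian variety. So the cokernel is finite, and hence trivial.

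Lift $b$ to $g\in\cG_1^u$ and put $\tau=(\Fr-1)g\in T_1(\breve k)\cap\cG_1^u$. Every $a\in\cG_1^u$ satisfies $2^na\to0$, so this intersection maps onto a subgroup $\Phi'\subset\Phi\{2\}$, with kernel $T_1^u$. As $b$ also has a rational lift, the class of $\tau$ lies in $\Phi'\cap(\Fr-1)\Phi$. Under either hypothesis this equals $(\Fr-1)\Phi'$. So we can change $g$ to make $\tau\in T_1^u$, and then, by Lang's theorem, to make $\tau=0$.
\end{proof}

\begin{lemma}\label{lem:disc}
Let $E$ be a smooth plane section over $k$, and let $y,y'$ be the images of $0,1$ under an analytic map $\DD\to E$. If $\theta[y]=\theta[y']$, then $[y]=[y']$.
\end{lemma}
\begin{proof}
With origin $y$, the point $b=3y'$ lies in $E^u(k)$ and lifts to $\cG(k)$. We must show that $\gamma(b)=0$. By Corollary~\ref{cor:path}, applied after the substitution $t\mapsto t/(1+t)$, the map $\gamma$ kills the image of $\cG^u(k)$.

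\step{Step 1: No stable double-six}
By Lemma~\ref{lem:galois}(i) and duality, $\Lambda^*/2\Lambda^*$ has no $G$-coinvariants. So, for $\Phi=\Phi(T)$, the map $\Fr-1$ is bijective on $\Phi/2\Phi$. It is then bijective on the subspace $\Phi\{2\}/2\Phi\{2\}$, and hence on $\Phi\{2\}$. By Lemma~\ref{lem:neron}, $b$ lifts to $\cG^u(k)$, and we are done.

\step{Step 2: Reduction to one norm class}
Now fix a stable double-six and put $\cG'=\cG/U$. If $e_1,\dots,e_n$ are the sizes of the inertia orbits on the six indices, then $\Phi(T')=\Z^n/(e_1,\dots,e_n)$. Its only possible non-zero $2$-primary torsion element is $(e_1/2,\dots,e_n/2)$. The sum of the coordinates modulo $6$ is non-zero on this element and vanishes on the image of $\Fr-1$. By Lemma~\ref{lem:neron}, $b$ lifts to some $b'\in\cG'^u(k)$.

Let $\beta:\cG'(k')\to k'^*/\Nm_K$ be the coboundary of $1\to U\to\cG\to\cG'\to0$. By Lemma~\ref{lem:galois}(ii), a point of $\cG'$ maps into $\ker\partial$ exactly when its value under $\beta$ lies in $\Nm_K\Nm_B$. The group $\Phi(U)$ is $\Z$ or $\Z/2$, so Lemma~\ref{lem:neron} shows that $\gamma$ kills $\cG'^u(k)\cap\ker\beta$. We may thus assume $\beta(b')\neq1$. Since $k^*/\Nm_K$ has order $2$, it suffices to find \emph{one} $b''\in\cG'^u(k)$ with $\beta(b'')\neq1$ and $\gamma(b'')=0$.

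Choose $d:\DD\to\cG'$ with $d(0)=0$ and $d(1)=b'$. As $K\langle t\rangle$ is principal, $\beta(d(t))$ is represented by a unit $f\in k\langle t\rangle$ with $f(0)=1$. So $f\equiv1\pmod\pi$. Since $f(1)\notin\Nm_K$, the field $K$ is ramified.

If a factor of $B$ is tame, then principal units of all valued fields lie in $\Nm_B$, and Corollary~\ref{cor:path} gives $\gamma(b')=0$. Otherwise, as $B$ has no quadratic factor, $B$ is a field and is a ramified quadratic extension of a cubic field $B_0$. It does not contain $K$, because $f(1)\in\Nm_K\Nm_B\setminus\Nm_K$.

\step{Step 3: A linear family of norm classes}
Let $\varpi$ be a uniformizer of $K$ and put $\epsilon=(\varpi-\bar\varpi)^2/\varpi\bar\varpi$. We use the following standard facts \cite[V, \S3]{Serre}. The number $|\bar a/a-1|^2$ equals $|\epsilon|$ if $a\in K^*$ has odd valuation, and is smaller otherwise. Some element of $1+\epsilon\cO_k$ is not a norm. Finally, $1-\epsilon(x+x^2)$ is the norm of $1+x(\varpi-\bar\varpi)/\varpi$, so $1+\epsilon e$ is a norm over any valued field when $|e|<1$.

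Normalize $\pi=\varpi\bar\varpi$ and write $f=1+\pi^jf_1$, where $f_1$ has non-zero reduction, of degree $m>0$. Then $j\le\operatorname{ord}\epsilon$. Changing $f$ by norms while keeping $f(0)=1$, make $j$ maximal and then $m$ minimal. We have
\[
\operatorname{ord}\Tr(\varpi^j)\geq\lfloor(j+\operatorname{ord}\epsilon+1)/2\rfloor\geq j.
\]
If $m$ were even, the norm of a suitable $1+a\varpi^jt^{m/2}$ would therefore cancel the leading term. So $m$ is odd.

Put $d_1(e)=\sum_{t^m=e}d(t)$. Then $\beta(d_1(e))=\prod_{t^m=e} f(t)=1+\pi^jf_2(e)$, where $f_2$ reduces to a non-zero multiple of $e$. So $f_2$ is an automorphism of $\DD$. After reparametrizing we obtain
\[
d_2:\DD\to\cG',\qquad d_2(0)=0,\qquad\beta(d_2(e))=1+\epsilon e .
\]

\step{Step 4: A path between the two norm classes}
Work over $B_0$. The invariant $|\epsilon|$ is the same for $KB_0/B_0$ as for $K/k$, since $\varpi$ still has odd valuation. We construct $e\in B_0(t)$ with these properties:
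\begin{itemize}
\item $|e|\le1$ on $I$, and $e(\infty)=0$;
\item $1+\epsilon e(0)$ is not a norm from $KB_0$;
\item at each point of $I$, $1+\epsilon e$ is a product of norms from $KB_0$ and from $B$.
\end{itemize}
Let $K'$ be the third quadratic subfield of $KB/B_0$.

Suppose that $K'=B_0(\sqrt{1-4c})$ is unramified, with $c$ integral. Let $t^2-a_1t+a_0$ be an Eisenstein polynomial for $KB_0$, with discriminant $\delta$, so that $|\delta/a_0|=|\epsilon|$. Then $t^2-a_1t+a_0+c\delta$ is an Eisenstein polynomial for $B$. Define $e$ by
\[
1+\epsilon e=\frac{t^2-a_1t+a_0+c\delta}{t^2-a_1t+a_0}.
\]
The first and third properties are clear. The uniformizer $a_0+c\delta$ is a norm from $B$ and not from $K'$, so it is not a norm from $KB_0$. This gives the second.

Suppose that $K'$ is ramified. Then $KB/B_0$ is totally ramified and $\varpi$ has even valuation in $KB$. So the invariant of $KB/K'$ is larger than $|\epsilon|$. Hence, for $v\in I$, every $a\in1+\epsilon\cO_{\cH(v)}$ is a norm for $KB\cH(v)/K'\cH(v)$. The quaternary form $\Nm_{B/B_0}\perp-a\Nm_{KB_0/B_0}$ is thus isotropic over its discriminant extension, and therefore over $\cH(v)$ \cite[Ch.~VII]{Lam}. So $a$ is a product of norms as required. Take $e=e_0/(1+t)$, with $e_0$ integral and $1+\epsilon e_0$ not a norm.

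In both cases, consider the map $t\mapsto\Tr_{B_0/k}d_2(e(t))$ to $\cG'$. It is defined on an affinoid containing $I$, and it sends $I$ into $\ker\partial$. Its value at $\infty$ is $0$. By Corollary~\ref{cor:path}, its value $b''$ at $0$ satisfies $\gamma(b'')=0$. The disc $t\mapsto\Tr_{B_0/k}d_2(e(0)t)$ shows that $b''\in\cG'^u(k)$. Finally, $\beta(b'')=\Nm_{B_0/k}(1+\epsilon e(0))$ is non-trivial by local class field theory.
\end{proof}

\subsection{Finishing the Proof of Theorem A}

\begin{proposition}\label{prop:cubic}
For every smooth cubic surface $V$ with a $k$-point and every cubic extension $L/k$, the map $M_2(k)\to M_2(L)$ is injective.
\end{proposition}
\begin{proof}
Let $z\in V(k)$ with $[z]=0$ over $L$. Corestriction gives $\theta[z]=0$. We may assume that $V$ has no line and is not rational, since otherwise $\theta$ is injective. We may also assume that the Hessian of $F$ is non-zero at $z$. Otherwise a rational line meets $V$ three times at $z$, and $[z]=0$.

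\step{Step 1: A minimal equation}
A \emph{frame} is a system of linear coordinates $x_0,\dots,x_3$ of determinant $1$, together with radii $r_i>0$, such that $|a_J|r^J\le1$ for every term $a_Jx^J$ of $F$. Put $\nu=\prod r_i$. Fix a vector representing $z$, and put $\|z\|=\max|x_i(z)|/r_i$. The discriminant and the Hessian give
\[
|\operatorname{disc}F|\,\nu^{24}\le1,\qquad|\operatorname{Hess}_F(z)|\,\nu^2\le\|z\|^4 .
\]
Choose a frame with $\nu$ maximal and, subject to this, with $\|z\|$ minimal. To see that one exists, fix the coordinates. Both problems are then linear programs in the numbers $\log_{|\pi|}r_i$, with integral constants and finitely many possible matrices. So the optima have bounded denominators, and the two inequalities show that they are attained, with rational exponents.

Rescale the $x_i$ so that $r_i=|\pi|^{w_i}$ with $0\le w_i<1$. Let $\Omega$ be the Gauss extension generated by an element $u$ with $|u|=|\pi|^{1/N}$. Here $N$ is sufficiently divisible, and we enlarge it when needed. The residue field is $\kk=\kappa(\sigma)$, where $\sigma$ is the residue of $u^N/\pi$. In the coordinates $y_i=x_i/u^{Nw_i}$ the form $F$ is integral. Its reduction defines a surface $\tilde V$ over $\kk$, with equation
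\[
\tilde F=\sum_{w\cdot J\in\Z}c_J\,\sigma^{w\cdot J}y^J,\qquad c_J\in\kappa .
\]

Call a point \emph{graded} if its coordinates lie in $\kappa$ and the non-zero ones have the same weight $w_i$. Call a linear subspace graded if graded points span it. The graded subspaces are the reductions of the subspaces defined over $k$, and graded flags lift. Changes among coordinates of equal weight turn a graded flag into a coordinate flag. A graded smooth point of $\tilde V$ lifts to $V(k)$, along a transversal line. Every $\kk$-point has a graded \emph{leading term}, formed from the coordinates for which $\operatorname{ord}_\sigma y_i+w_i$ is least. So a system of weighted homogeneous equations with a solution over $\kk$ has a graded solution.

Let $\omega\in\mathbb R^4$ satisfy $\omega\cdot J\le0$ for all monomials of $\tilde F$. Then we may multiply $r_i$ by $\rho^{\omega_i}$, for $\rho$ slightly greater than $1$. Hence $\sum\omega_i\le0$. If $\sum\omega_i=0$ and $\omega_0>0$, then moreover $\tilde z\neq(1:0:0:0)$. Taking $\omega=(1,1,1,-2)$ shows that $\tilde V$ contains no graded plane.

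\step{Step 2: Two remarks}
\emph{(a) If $y,y'\in V(k)$ have the same smooth reduction and $\theta[y]=\theta[y']$, then $[y]=[y']$.} Choose a graded plane that contains the reduction of the line $yy'$ and is not tangent at $\tilde y$. Lift it to a plane through $y$ and $y'$ with smooth section $E$. The tube of $\tilde y$ in $E$ is an open disc over $k$, with a ratio $x_i/x_j$ as coordinate. Apply Lemma~\ref{lem:disc} to a closed subdisc.

\emph{(b)} Let $z'\in V(k)$ be the third point on a tangent line at $z$, so that $[z']=0$. By hypothesis and Fact~\ref{fact:R}(iii), there is a morphism $f:\PP^1_L\to V$ with $f(0)=z$ and $f(\infty)=z'$. Write $f=\sum f_mt^m$ with $f_m\in L^4$. At $\eta_\rho$ a single term dominates, except for finitely many radii $\rho$, which we may assume to lie in $|\Omega^*|$. At these radii $f$ reduces to morphisms $\tilde f_1,\dots,\tilde f_n:\PP^1\to\tilde V$ over the residue field $\kk_L$ of $L\Omega$. They form a chain from $\tilde z$ to $\tilde z'$, with $\tilde f_j(\infty)=\tilde f_{j+1}(0)$. The degree of $\kk_L/\kk$ is odd.

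\step{Step 3: Graded singular points}
Let $s=(1:0:0:0)$ be singular, so that $\tilde F=y_0q+c$ with $q,c$ forms in $y_1,y_2,y_3$. Call a zero of $q$ \emph{radical} if it lies in the kernel of the polar form. The vector $\omega=(2,-1,0,0)$ shows that $q$ has at most one graded radical zero. Suppose that it has one, so that $q=q(y_1,y_2)$. Then $\omega=(2,-1,-1,0)$ shows that $\tilde z\neq s$, and $\omega=(4,-2,-2,1)$ shows that $y_3^3$ occurs in $c$. In particular, the line through $s$ in the radical direction meets $\tilde V$ only at $s$. There are three cases.

\emph{Case 1: $q$ has a graded zero that is not radical.} Any such direction lies in a graded plane whose section has a split node at $s$. Smooth plane sections with this reduction and a rational point are split Tate curves. If $\tilde z=s$, or if $q$ vanishes on the direction of $\tilde z$, we can take such a curve through $z$. Lemma~\ref{lem:tate}, applied to $z$ and $z\circ z$, gives $[z]=0$ over $\Omega$.

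Otherwise take any such Tate curve over $k$. Its points reducing to $s$ form an annulus. For $N$ large, this annulus contains the third point $w$ of a tangent line over $\Omega$. Then $z\circ w$ reduces to $s$ and $[z\circ w]=[z]$, so the same argument applies to $z\circ w$. By Corollary~\ref{cor:gauss}, $[z]=0$ over $k$.

\emph{Case 2: the only graded zero of $q$ is radical.} The plane spanned by $\tilde z$ and the radical line cuts out a cuspidal cubic. Its smooth locus is an affine line containing $\tilde z$. Lift the plane to a $k$-plane through $z$ with smooth section $E$. The tube of the affine line is a closed disc over $k$, with a ratio $x_i/x_j$ as coordinate, and it contains $z$ and $z\circ z$. Lemma~\ref{lem:disc} gives $[z]=0$.

\emph{Case 3: $q$ has no graded zero.} Then $q$ is anisotropic over $\kk$, and over $\kk_L$ by Springer's theorem. We claim that $\tilde z\neq s$. Suppose that $\tilde z=s$. Every graded line through $s$ meets $\tilde V$ there exactly twice, so $\tilde z'\neq s$ in Step 2(b). Hence some $\tilde f_j$ is non-constant with $\tilde f_j(0)=s$. Its tangent direction is a zero of $q$ over $\kk_L$, a contradiction.

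So we may assume that \emph{$\tilde z$ is smooth and every graded singular point has an anisotropic tangent cone}.

\step{Step 4: The reduction contains a graded line}
Call the line $\ell$. It contains no graded singular point, since its direction would be a zero of the tangent cone. So its singular points, which are the common zeros of two binary quadratic forms, have degree $2$ over $\kk$.

Let $\kk'/\kk$ be an extension in which $\kk$ is algebraically closed. We claim that every plane section of $\tilde V$ over $\kk'$, other than $3\ell$, has a smooth $\kk'$-point. A plane that does not contain $\ell$ meets it at such a point. A section in which $\ell$ is a simple component has many. At most one other plane contains $\ell$. That plane is graded, so it is not contained in $\tilde V$. Its section is $2\ell+\ell'$, which has smooth points unless $\ell'=\ell$. This proves the claim.

Choose a graded plane through $\tilde z$ that is not tangent there and does not contain $\ell$. Lift it to a smooth plane section $E$ through $z$ over $k$. Let $z'=z\circ z$ on $E$, and take $f$ as in Step 2(b). Let $C$ be the component of the reduction of $E$ through $\tilde z$, and let $\Omega'$ be the completion of $\Omega(E)$ at $C$. Choose $Q\in E(L\Omega')$ with the same reduction as the tautological point. We take it general, so that $z\circ Q$ and $z'\circ Q$ each have three non-collinear conjugates over $\Omega'$.

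Put $P(t)=f(t)\circ Q$. Its three conjugates span a plane over $\Omega'(t)$. The section $E_t$ of this plane is smooth, since $E_0=E_\infty=E$. We show that $E_t$ has a point over $\cH(v)$ for every $v\in I$. This is clear at $0$ and $\infty$. At $v=\eta_\rho$ the residue field is $\kk(C)$ or a rational function field over it. By the claim and Hensel's lemma, we may assume that $3\ell$ is a plane section, and it suffices to show that the reduction of $P(v)$ is not on $\ell$.

The projection $\psi$ from $\ell$ is not constant on $C$. Otherwise $C$ would be a second line through a smooth point of $\ell$, whose tangent section is $3\ell$. The reduction $\tilde Q$ is a generic point of $C$ over the field of definition of the reduction $\tilde f$ of $f(v)$. If $\tilde f\notin\ell$, then $\psi(\tilde f)\neq\psi(\tilde Q)$, so the line joining them misses $\ell$. If $\tilde f\in\ell$, then $\tilde f$ is a smooth point, and that line is transversal to $\tilde V$ there. In both cases the reduction of $P(v)$ is not on $\ell$.

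So $E_t$ has analytic points locally near $I$. Applying \eqref{eq:pic} to the divisor $\Tr_{L/k}P(t)$ on $E_t$ gives a section $\gamma$ near $I$. Over $L\Omega'(t)$ this divisor is equivalent to $P(t)+h-P'(t)$, where $P'(t)$ is the third point on the line through the other two conjugates. Both $P$ and $P'$ are rational curves over $L\Omega'$. Hence $\gamma+\gamma(0)$ is negligible, and Theorem~\ref{thm:rigid} gives
\[
[z]+[\Tr Q]=\gamma(0)=\gamma(\infty)=[z']+[\Tr Q].
\]
So $[z]=0$ over $\Omega'$, and over $k$ by Corollary~\ref{cor:gauss}.

\step{Step 5: The reduction contains no graded line}
It suffices to find a graded line that meets $\tilde V$ in $\tilde z+2\tilde y$, with $\tilde y$ graded and smooth. If $\tilde y\neq\tilde z$, lift $\tilde y$ to $y\in V(k)$ and apply Step 2(a) to $y$ and $y\circ z$. If $\tilde y=\tilde z$, lift the line to a tangent line at $z$ and apply Step 2(a) to $z$ and $z'$.

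Choose coordinates with $\tilde z=(1:0:0:0)$ and
\[
\tilde F=y_0^2y_3+y_0\,q(y_1,y_2,y_3)+c(y_1,y_2,y_3),
\]
up to a scalar. A graded zero of $q(y_1,y_2,0)$ gives a line as required. So we may assume that there is none, and then $y_1^2$ and $y_2^2$ both occur in $q$. Also $c(y_1,y_2,0)\neq0$, since $\tilde V$ does not contain the line $y_0=y_3=0$. After possibly exchanging $y_1$ and $y_2$, we have modulo $\Z$
\[
2w_0+w_3\equiv w_0+2w_1\equiv w_0+2w_2\equiv3w_1\equiv0 .
\]
So $w_0=w_1=w_3$, and $w_2\equiv w_0$ or $w_2\equiv w_0+\frac12$. Rescaling $F$ and the radii, we may assume that $w_0=0$.

If $w_2=0$, then $\tilde V$ is defined over the finite field $\kappa$, and the conic $q=0$ has a $\kappa$-point. On the corresponding line the residual equation $y_0^2y_3+c=0$ has a rational double root $\tilde y$, because $\kappa$ is perfect of characteristic $2$. This point is smooth, since no ternary quadratic form over $\kappa$ is anisotropic.

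If $w_2=\frac12$, then
\[
\tilde F=\varphi(y_0,y_1,y_3)+\sigma y_2^2\,l(y_0,y_1,y_3),
\]
with $\varphi$ cubic and $l\ne0$ linear over $\kappa$. The curve $\Gamma:\varphi=0$ has the smooth point $\tilde z$ and contains no rational line, so it is geometrically integral. The intersection $\Gamma\cap\{l=0\}$ is a closed point of degree $3$, since a rational point on it would lie on a graded line through $e=(0:0:1:0)$. We need a smooth point $\tilde y\in\Gamma(\kappa)$ with $\tilde z+2\tilde y\sim h$.

If $\Gamma$ is singular, then by Step 3 it has a non-split node. Its smooth rational points form a group of odd order $|\kappa|+1$, so $\tilde y$ exists. If $\Gamma$ is smooth, we must show that $\tilde z$ vanishes in $\Pic\Gamma/(2,h)$.

\step{Step 6: The remaining elliptic curve}
As $[L:k]$ is odd, it suffices to prove this vanishing over the residue field of $L$. Rescaling $x_2$ puts the equation over $L$ in the same form, so let $\pi$ and $\kappa$ now refer to $L$. Points of $V(L)$ reduce to $\Gamma(\kappa)\cup\{e\}$, and the ends of the curves $\tilde f_j$ lie in this set too. Let $\delta$ be the class map from $\Gamma(\kappa)$ to $\Pic\Gamma/(2,h)$, extended by $\delta(e)=0$. In Step 2(b), take a tangent line that reduces to the line $\tilde ze$, so that $\tilde z'=e$. It remains to prove that $\delta(\tilde f_j(0))=\delta(\tilde f_j(\infty))$ for each non-constant $\tilde f_j$.

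Let $\rho$ be the radius of $\tilde f_j$, and let $d\geq1$ be minimal with $\rho^d=|a|$ for some $a\in L$. The residue field of $L(t)$ at $\eta_\rho$ is $\kappa(s)$, where $s$ is the residue of $t^d/a$. The coordinates $x_0,x_1,x_3$ of $f$ reduce to a morphism $A:\PP^1_\kappa\to\PP^2$ in the variable $s$. Since $\Gamma$ contains no rational curve, $y_2$ is non-zero on $\tilde f_j$. Also $l(A)\neq0$, since $\Gamma\cap\{l=0\}$ has no rational point. So $\varphi(A)/l(A)^3$ is the residue of a unit of the form $\pi g^2$, with $g\in L(t)$.

Write $g$ as a unit times a monomial of degree $m$. Then $d\mid2m$ and $d\nmid m$, so this residue is $s$ times a square. Therefore
\[
A^*\Gamma\equiv A^*\{l=0\}+(0)+(\infty)\pmod2 .
\]
Each of $A(0)$ and $A(\infty)$ lies on exactly one of $\Gamma$ and $\{l=0\}$. The corresponding end of $\tilde f_j$ is that point in the first case, and is $e$ in the second. All other points of odd multiplicity in $A^*\Gamma$ lie over $\Gamma\cap\{l=0\}$, which has class $h$. The intersection cycle $A_*A^*\Gamma$ is a multiple of $h$ in $\Pic\Gamma$. Hence $\delta(\tilde f_j(0))+\delta(\tilde f_j(\infty))=0$, as required.
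\end{proof}

\begin{proof}[Proof of Theorem A]
Let $x,y\in V(k)$ be Brauer equivalent. By Theorem~\ref{thm:known}(ii) they are rationally equivalent, so $\theta(x)=\theta(y)$. If $V$ contains a line or is rational, we are done. Otherwise take the tower of Lemma~\ref{lem:galois}(iii). By Theorem~\ref{thm:known}(i), $[x]=[y]$ over its top field. By Proposition~\ref{prop:cubic}, applied at each step, $[x]=[y]$ in $M_2(k)$. By Theorem B, $x$ and $y$ also agree in $M_3(k)$. So they are $R$-equivalent. The converse holds over every field.
\end{proof}

\section{Disclosure of Artificial Intelligence (AI) Use}

This paper, including its proofs, was written by an AI system. It has not been refereed or formally verified.

\end{document}
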